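\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}
\usepackage[nottoc]{tocbibind}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\vol}{vol}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{cor}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Lengths of minimal geodesics determine the Anosov property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(M,g)$ be an arbitrary closed Riemannian manifold, possibly with conjugate points. Suppose that it has the same marked length spectrum as a manifold of the same dimension with Anosov geodesic flow, for instance one of negative curvature. We prove that all geodesics of $g$ are minimal on the universal cover and that the geodesic flow of $g$ is Anosov. This holds in every dimension and requires no pinching. For surfaces it extends the rigidity theorem of Guillarmou, Lefeuvre and Paternain from Anosov competitors to all Riemannian metrics.
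\end{abstract}

\tableofcontents

\section{Introduction and main results}

Let $(M,g)$ be a closed connected smooth Riemannian manifold of dimension $n\ge2$, with universal cover $\tilde M$, distance $d$ on $\tilde M$ and deck group $\Gamma$. We write $\phi^t$ for the geodesic flow and $c_v$ for the geodesic with initial vector $v$. A geodesic $c:\R\to\tilde M$ is \emph{minimal} if $d(c(s),c(t))=|s-t|$ for all $s,t$. The unit vectors tangent to minimal geodesics form a closed invariant set $\tilde\M\subset S\tilde M$. Its projection $\M$ is all of $SM$ precisely when $g$ has no conjugate points.

The set $\M$ is the part of the flow that is tied to the large scale geometry of $\tilde M$. Its topological entropy is at least the volume entropy \cite{KH}, and Knieper, Ogouyandjou and Schr\"oder \cite{KOS} proved equality on surfaces. A much finer large scale invariant is the \emph{stable marked length spectrum}
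\[ \ell(\gamma):=\lim_{k\to\infty}\frac1k\, d(x,\gamma^kx),\qquad \gamma\in\Gamma. \]
The usual marked length spectrum assigns to $\gamma$ the length $L(\gamma)$ of a shortest loop in its free homotopy class. It determines $\ell$, since $\ell(\gamma)=\lim L(\gamma^k)/k$, and $L=\ell$ if there are no conjugate points. Burns and Katok \cite{BK} conjectured that negatively curved metrics with the same marked length spectrum are isometric. Otal \cite{O1} and Croke \cite{Cr} proved this for surfaces, and their result was extended as follows. We call a metric \emph{Anosov} if its geodesic flow is.

\begin{theorem}[\cite{CFF}, \cite{GLP}]\label{known}
Let two metrics on a closed oriented surface of genus $\ge2$ have the same marked length spectrum. Suppose that one is nonpositively curved and the other has no conjugate points, or that both are Anosov. Then they differ by a diffeomorphism isotopic to the identity.
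\end{theorem}

In higher dimensions the conjecture holds if one metric is locally symmetric \cite{Ha,BCG} or if the two metrics are close \cite{GL}. In all these results \emph{both} metrics are free of conjugate points from the outset. There is a reason for this: $\ell$ only sees minimal geodesics, and it does not change if $g$ is enlarged in a region which they avoid. It is thus conceivable that a metric with many conjugate points and a thin set $\M$ imitates the lengths of a negatively curved one. Bangert \cite{Ba} excluded the analogous phenomenon for flat $2$-tori. On higher genus surfaces, Cossarini and Sabourau \cite{CS} recently obtained an area inequality with no restriction on the second metric. Our main result excludes the phenomenon for all Anosov metrics, in all dimensions.

\begin{theorem}\label{main}
Let $(M_0,g_0)$ be a closed manifold with Anosov geodesic flow and let $(M,g)$ be any closed Riemannian manifold of the same dimension. Suppose that the two fundamental groups are identified in such a way that $\ell=\ell_0$. Then
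\begin{itemize}
\item[(i)] $g$ has no conjugate points;
\item[(ii)] the geodesic flow of $g$ is Anosov;
\item[(iii)] the two geodesic flows are conjugate by a homeomorphism which preserves the Liouville measures, so that $\vol(M,g)=\vol(M_0,g_0)$.
\end{itemize}
\end{theorem}

We do not assume that $M$ is aspherical. The product $M_0\times S^2$ shows that the assumption on the dimension is needed. The hypothesis $\ell=\ell_0$ holds whenever some equivariant map $\tilde M\to\tilde M_0$ changes distances by a bounded amount. So the Anosov property, although defined by Jacobi fields, is an invariant of the large scale geometry. For pairs of negatively curved metrics, equality of volumes was proved in \cite{Ha} when one Anosov splitting is $C^1$; see also \cite{GRH}.

Theorem \ref{main} allows us to drop all assumptions on the second metric in the rigidity theorems of \cite{GLP} and of Katok \cite{Ka}.

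\begin{cor}\label{rigid}
Let $g_0$ be an Anosov metric and $g$ an arbitrary metric on $M$, with $\ell=\ell_0$. If $M$ is an oriented surface, then $g$ and $g_0$ differ by a diffeomorphism isotopic to the identity. In any dimension, if $g$ is conformal to $g_0$, then $g=g_0$.
\end{cor}

It also has consequences in which no isometry appears.

\begin{cor}\label{dyn}
Let $(M_0,g_0)$ be Anosov.
\begin{itemize}
\item[(i)] If $n\ge3$, every geodesic flow of a closed manifold which is topologically conjugate to that of $g_0$, preserving time, is Anosov.
\item[(ii)] For every $C^\infty$-compact set $\mathcal K$ of metrics on $M_0$ there are a finite set $F\subset\Gamma$ and $\e>0$ such that each $g\in\mathcal K$ with $|\ell-\ell_0|<\e$ on $F$ is Anosov.
\end{itemize}
\end{cor}

The paper has four further sections. In section \ref{s2} we bound the cross ratio of $g_0$ by the cost of exchanging the ends of two minimal geodesics of $g$. In section \ref{s3} we deduce that the Morse correspondence between the two kinds of geodesics has a rectifiable graph and is symplectic almost everywhere. Hence $\M$ has positive Liouville measure, and Pesin theory leads to $\M=SM$. Section \ref{s4} proves uniform hyperbolicity by comparing the Jacobians of the two exponential maps. Section \ref{s5} contains the remaining proofs.

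Two ideas are borrowed. The exchange of ends is the argument behind Mather's graph theorem \cite{Mat}. The passage from a one-sided quadratic inequality to a Lipschitz graph is due to Minty \cite{Mi}, and was used for optimal transport in \cite{MPW}.

\section{Minimal geodesics and the cross ratio}\label{s2}

Until the end of section \ref{s4} we assume the hypotheses of theorem \ref{main}, and we put $m=n-1$. Objects belonging to $g_0$ carry the index $0$. The letter $C$ denotes constants depending only on the two metrics.

Jacobi fields are always normal. Those along $c_v$ form a space $\J_v$, which is the tangent space at $v$ of any transversal to the flow. It carries the symplectic form
\[ \omega(J,Y)=\langle J,Y'\rangle-\langle J',Y\rangle . \]
Locally the Liouville measure is the product of $dt$ with the transverse measure $\nu=|\omega^m|/m!$. For a minimal segment from $y$ to $z$, let $A(y,z)$ be the map sending $J'$ at $y$ to $J$ at $z$, for Jacobi fields vanishing at $y$. We put $\Theta(y,z)=|\det A(y,z)|=\Theta(z,y)$.

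\subsection{The background metric}

We use the following standard properties of Anosov metrics, cf.\ \cite{Eb,KH,Kl,Kn,Ru}.

\begin{itemize}
\item[(A1)] $g_0$ has no conjugate points, $\tilde M_0$ is Gromov hyperbolic, and $\Gamma$ acts minimally on its boundary $\partial\Gamma\cong S^m$. The manifold $\G_0$ of oriented geodesics is identified with the set of pairs $(\eta,\xi)$ of distinct boundary points. The axes $(\gamma^-,\gamma^+)$ are dense in $\G_0$, and $\Gamma$ acts ergodically on $(\G_0,\nu_0)$.
\item[(A2)] The Gromov product $(y|z)=\frac12(d_0(o,y)+d_0(o,z)-d_0(y,z))$ extends continuously to pairs of distinct points of $\tilde M_0\cup\partial\Gamma$. It is locally H\"older on $\G_0$ with respect to a visual metric.
\item[(A3)] The sets $\{\xi=\mathrm{const}\}$ and $\{\eta=\mathrm{const}\}$ are the smooth leaves of two foliations of $\G_0$. Their tangent spaces $E_0^s,E_0^u$ are continuous, Lagrangian, and consist of the stable and unstable Jacobi fields. These satisfy $J'=U^sJ$ and $J'=U^uJ$, where $U^s,U^u$ are bounded and $U^u-U^s\ge C^{-1}$.
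\item[(A4)] For points at distance $\ge1$, the function $\log\Theta_0$ is additive along geodesics up to a bounded error. It changes by a bounded amount when the endpoints move by a bounded amount.
\end{itemize}

For $w=(\eta,\xi)$ and $w'=(\eta',\xi')$ in $\G_0$ with $\eta\ne\xi'$ and $\eta'\neq\xi$, the \emph{cross ratio} is
\[ Q(w,w'):=2\big[(\eta|\xi)+(\eta'|\xi')-(\eta|\xi')-(\eta'|\xi)\big]. \]
It is continuous and $\Gamma$-invariant, and it vanishes if $\eta=\eta'$ or $\xi=\xi'$. On $T_w\G_0$ we define the quadratic form
\[ q_0(J^s+J^u):=\omega_0(J^s,J^u)=\langle J^s(0),(U^u-U^s)J^u(0)\rangle . \]
It is uniformly positive definite on the $m$-dimensional space $V_0=\{J^s(0)=J^u(0)\}$. The two parts of the next lemma are known, see \cite{O2} and \cite[Appendix B]{Li}.

\begin{lemma}\label{cross}
\begin{itemize}
\item[(i)] Let $\alpha,\beta\in\Gamma$ have axes $w,w'$ for which $Q(w,w')$ is defined. Then $\ell_0(\alpha^k\beta^l)-k\ell_0(\alpha)-l\ell_0(\beta)\to Q(w,w')$ as $k,l\to\infty$.
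\item[(ii)] In a chart at $w_0\in\G_0$, with $q_0$ taken at $w_0$, we have
\[ Q(w,w')=q_0(w'-w)+o(|w'-w|^2)\qquad\text{as } w,w'\to w_0 .\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) The Busemann cocycle $\sigma(\gamma,\xi)=d_0(o,\gamma o)-2(\gamma^{-1}o|\xi)$ satisfies $\sigma(\gamma,\gamma^+)=\ell_0(\gamma)$. Hence
\[ \sigma(\alpha^k,\xi)-k\ell_0(\alpha)=2(\alpha^{-k}o|\alpha^+)-2(\alpha^{-k}o|\xi), \]
and likewise for $\beta$. For $\gamma=\alpha^k\beta^l$ we have $\ell_0(\gamma)=\sigma(\alpha^k,\beta^l\gamma^+)+\sigma(\beta^l,\gamma^+)$. Since $\gamma^+\to\alpha^+$ and $\beta^l\gamma^+\to\beta^+$, the claim follows from (A2).

(ii) Let $b_\xi$ be the Busemann function vanishing at $o$. Along the geodesic $(\eta,\xi)$ we have $b_\eta+b_\xi=-2(\eta|\xi)$. Join the points $(\eta,\xi)$, $(\eta,\xi')$, $(\eta',\xi')$, $(\eta',\xi)$ cyclically by arcs in the two foliations. Lift these arcs successively to strong unstable and strong stable leaves in $S\tilde M_0$. On the four lifts $b_\eta,b_{\xi'},b_{\eta'},b_\xi$ are constant in turn, so the lifted path fails to close up by a flow time $\pm Q$. The contact form vanishes on strong leaves. By Stokes' theorem, $Q$ is the symplectic area of the quadrilateral, up to a fixed sign.

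Near $w_0$ the leaves are graphs of arbitrarily small slope over $E_0^s(w_0)$ and $E^u_0(w_0)$. So we may choose arcs of length $O(|w'-w|)$ lying within $o(|w'-w|)$ of the parallelogram spanned by the stable and unstable components of $w'-w$. This gives the formula up to sign. The sign is as stated, because $Q\le0$ for geodesics through a common point, while $q_0$ is negative definite on $\{J(0)=0\}$.
\end{proof}

\subsection{Jacobi fields along minimal geodesics}

As $\tilde M_0$ is contractible, there is a continuous equivariant map $f:\tilde M\to\tilde M_0$. It is a quasi-isometry, so $\tilde M$ is hyperbolic with boundary $\partial\Gamma$. By the Morse lemma there is $r_0$ such that $f$ maps each minimal segment or geodesic to within Hausdorff distance $r_0$ of the $g_0$-geodesic with the corresponding endpoints. The \emph{Morse correspondence}
\[ \Phi:\tilde\M\to\G_0,\qquad \Phi(v)=(v^-,v^+):=(c_v(-\infty),c_v(+\infty)), \]
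is continuous, equivariant and onto. The minimal geodesics lying over a compact subset of $\G_0$ all meet one compact subset of $\tilde M$.

Let $c$ be a minimal geodesic. Then $d$ is smooth near $(c(s),c(t))$ for $s<t$. If $t-s\ge1$, its Hessian there is bounded by $C$. Indeed, for a fixed small $\e$ the function $d(y,z)$ lies between
\[ t-s+2\e-d(c(s-\e),y)-d(z,c(t+\e)) \]
and
\[ t-s-2\e+d(y,c(s+\e))+d(c(t-\e),z), \]
and both touch it at this point. In terms of Jacobi fields along $c$, the bound reads
\begin{equation}\label{hess}
|J'(s)|+|J'(t)|\le C\big(|J(s)|+|J(t)|\big)\qquad (t-s\ge1).
\end{equation}

For points $y,x,z$ in this order on $c$, let $H(y,x,z)$ be the Hessian at $x$ of $d(y,\cdot)+d(\cdot,z)$, restricted to $\dot c^\perp$. It is positive definite, and bounded by $C$ if $x$ has distance $\ge1$ from $y$ and $z$. A Jacobi field $Y$ vanishing at $y$ satisfies $Y(z)=A(x,z)H(y,x,z)Y(x)$. To see this, subtract from $Y$ the field which agrees with it at $x$ and vanishes at $z$. Thus
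\begin{equation}\label{factor}
A(y,z)=A(x,z)\,H(y,x,z)\,A(y,x).
\end{equation}

Given $S,T>0$, write $J\in\J_{\dot c(0)}$ as $J=Y+Z$ with $Y(-S)=0$ and $Z(T)=0$. With $H=H(c(-S),c(0),c(T))$ we define
\[ q_{S,T}(J):=\omega(Z,Y)=\langle Z(0),HY(0)\rangle . \]
This form is negative definite on the vertical space $V=\{J(0)=0\}$, and
\begin{equation}\label{quarter}
q_{S,T}(J)\le\tfrac14\langle HJ(0),J(0)\rangle .
\end{equation}
Evaluating $\omega(Z,Y)$ at time $-S$ gives
\begin{equation}\label{mixed}
q_{S,T}(J)=-\partial_y\partial_z d\,\big(J(-S),J(T)\big),
\end{equation}
where the mixed Hessian is taken at $(c(-S),c(T))$. It vanishes when either argument is tangent to $c$.

\subsection{An exchange inequality}

For $\gamma\ne1$, a minimal geodesic $c$ with endpoints $(\gamma^-,\gamma^+)$ is called a \emph{$\gamma$-geodesic} if there are $k_j,t_j\to\infty$ with
\[ D\gamma^{-k_j}\dot c(t_j)\to\dot c(0),\qquad t_j-k_j\ell(\gamma)\to0 . \]
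This property does not depend on the choice of the origin on $c$.

\begin{lemma}
There is a $\gamma$-geodesic for every $\gamma\neq1$.
\end{lemma}

\begin{proof}
The set $\Phi^{-1}(\gamma^-,\gamma^+)$ is nonempty, flow invariant and compact modulo $\gamma$. On it, the continuous function $b(v)=-b_{\gamma^+}(f(c_v(0)))$ satisfies $b\circ D\gamma=b+\ell(\gamma)$. The point $c_v(t)$ lies at bounded distance from $\gamma^kc_v(0)$ for some $k=b(\phi^tv)/\ell(\gamma)+O(1)$. By minimality $b(\phi^tv)/t\to1$.

So $b\circ\phi^1-b-1$ is a function on the compact quotient with mean zero for every $\phi^1$-invariant measure. Fix an ergodic one. By Atkinson's theorem \cite{At}, almost every $v$ has times $t_j\to\infty$ at which it returns arbitrarily close to itself in the quotient while the Birkhoff sums of this function tend to $0$. Then $c_v$ is a $\gamma$-geodesic.
\end{proof}

Let $\tilde\PP\subset\tilde\M$ be the closure of the set of vectors tangent to $\gamma$-geodesics, for all $\gamma\ne1$. Let $\PP$ be its projection to $SM$. These sets are flow invariant, and $\Phi(\tilde\PP)=\G_0$ because axes are dense.

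\begin{prop}\label{exchange}
Let $v,v'\in\tilde\PP$ with $v^-\ne v'^+$ and $v'^-\ne v^+$. Write $c=c_v$ and $c'=c_{v'}$. Then for all $S,T>0$
\[ Q(\Phi v,\Phi v')\le d(c(-S),c'(T))+d(c'(-S),c(T))-2(S+T). \]
\end{prop}

\begin{proof}
By continuity we may assume that $c$ is an $\alpha$-geodesic, with sequences $k_j,t_j$, and that $c'$ is a $\beta$-geodesic, with sequences $l_j,s_j$. We drop the index $j$.

Follow $c$ from $c(T)$ to $c(t-S)$, which is $o(1)$-close to $\alpha^kc(-S)$. Pass to $\alpha^kc'(T)$ by a shortest path. Follow $\alpha^kc'$ up to time $s-S$, arriving $o(1)$-close to $\alpha^k\beta^lc'(-S)$. Finally pass to $\alpha^k\beta^lc(T)$. The length of this path is at least $\ell(\alpha^k\beta^l)$. It equals $k\ell(\alpha)+l\ell(\beta)+o(1)$ plus the right hand side of the claim. Now use $\ell=\ell_0$ and lemma \ref{cross} (i).
\end{proof}

\begin{cor}\label{local}
\begin{itemize}
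\item[(i)] Distinct geodesics of $\tilde\PP$ with the same backward endpoint are disjoint.
\item[(ii)] Let $\Sigma$ be a transversal through $v_0\in\tilde\PP$ and fix $S,T>0$. In charts at $v_0$ and $\Phi v_0$, as $v,v'\to v_0$ within $\Sigma\cap\tilde\PP$,
\[ q_0(\Phi v'-\Phi v)\le q_{S,T}(v'-v)+o\big(|v'-v|^2+|\Phi v'-\Phi v|^2\big). \]
\end{itemize}
\end{cor}

\begin{proof}
(i) Suppose that they meet at time $0$. Then the right hand side in proposition \ref{exchange} is negative, since a path with a corner is not shortest. The left hand side is zero.

(ii) The right hand side in proposition \ref{exchange} is the second difference $d(y,z')+d(y',z)-d(y,z)-d(y',z')$, where $y,z$ and $y',z'$ are the points of $c$ and $c'$ at times $-S,T$. Expand it using \eqref{mixed}, and expand $Q$ using lemma \ref{cross} (ii).
\end{proof}

\section{Absence of conjugate points}\label{s3}

\subsection{The Morse correspondence and the Liouville measure}

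\begin{prop}\label{liouville}
\begin{itemize}
\item[(i)] $\PP$ has positive Liouville measure. At almost every $v\in\PP$, all Lyapunov exponents on $\J_v$ are nonzero.
\item[(ii)] There is an integer $n_0\geq1$ such that exactly $n_0$ geodesics of $\tilde\PP$ lie over $\nu_0$-almost every point of $\G_0$. The map $\Phi$ pushes the measure $\nu$ on the geodesics of $\tilde\PP$ forward to $n_0\nu_0$.
\item[(iii)] There is a Liouville integrable function $u$ on $\PP$ such that, for almost every $v\in\PP$ and all $S,T>0$,
\[ \|H(c_v(-S),c_v(0),c_v(T))^{-1}\|\le u(v)^2 .\]
\end{itemize}
\end{prop}

\begin{proof}
\underline{Step 1.} (rectifiability) Let $\Sigma$ be a small compact transversal through $v_0\in\tilde\PP$, and put
\[ \RR:=\{(v,\Phi v): v\in\Sigma\cap\tilde\PP\}\subset\Sigma\times\G_0 . \]
The form $q_0-q_{1,1}$ is positive definite on the $2m$-dimensional subspace $V\oplus V_0$ of the $4m$-dimensional tangent space. By corollary \ref{local} (ii), the secants of $\RR$ avoid a cone around this subspace if $\Sigma$ is small enough. Hence $\RR$ is a compact subset of the graph of a Lipschitz map $\R^{2m}\to\R^{2m}$.

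So $\RR$ has finite $2m$-dimensional Hausdorff measure $\mathfrak h$. At $\mathfrak h$-almost every point it has an approximate tangent plane $L_v\subset\J_v\oplus T_{\Phi v}\G_0$ of dimension $2m$. All vectors of $L_v$ are limits of rescaled secants. Corollary \ref{local} (ii), applied at $v$, gives
\begin{equation}\label{tangent}
q_0(J_0)\le q_{S,T}(J)\qquad\text{for all }(J,J_0)\in L_v\text{ and all }S,T>0.
\end{equation}
Sliding along the flow from one transversal to another is a smooth map. Therefore $L_v$, viewed as a space of pairs of Jacobi fields, depends only on the geodesic $c_v$.

\underline{Step 2.} (two invariant measures) Let $j$ and $j_0$ be the Jacobians of the projections from $\RR$ to $(\Sigma,\nu)$ and to $(\G_0,\nu_0)$. The transverse measures $j\mathfrak h$ and $j_0\mathfrak h$ are invariant under $\Gamma$ and under changes of transversal. Multiplied by $dt$, they define flow invariant measures $\mu$ and $\mu_0$ on $\PP$. Both are finite, as finitely many flow boxes cover $\PP$. By the area formula $\mu$ is the Liouville measure restricted to $\PP$. Moreover $\mu_0\ne0$, since countably many sets $\RR$ project onto all of $\G_0$.

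We use the norms $|J|_v=|J(0)|+|J'(0)|$ and $|J_0|_v=\max(|J_0|+|J_0'|)$. The maximum is taken over the points of the geodesic $\Phi v$ within distance $r_0$ of $f(c_v(0))$. As $t\to+\infty$, the norm $|J_0|_{\phi^tv}$ decays exponentially if $J_0\in E_0^s$ and grows exponentially otherwise. The same holds for $E_0^u$ as $t\to-\infty$.

\underline{Step 3.} (splitting of $L_v$) We claim that for $(\mu+\mu_0)$-almost every $v$ there are a splitting $L_v=L^s\oplus L^u$ and times $S_k,T_k\to\infty$ such that
\begin{align*}
(J,J_0)\in L^s&\ \Longrightarrow\ J_0\in E_0^s\ \text{ and }\ |J|_{\phi^{T_k}v}\to0,\\
(J,J_0)\in L^u&\ \Longrightarrow\ J_0\in E_0^u\ \text{ and }\ |J|_{\phi^{-S_k}v}\to0 .
\end{align*}

Where $j_0>0$, the plane $L_v$ is the graph of a linear map $\Psi_v:T_{\Phi v}\G_0\to\J_v$. By Poincar\'e recurrence for $\mu_0$, the norm of $\Psi_{\phi^tv}$ stays bounded along some times $T_k\to\infty$ and $-S_k\to-\infty$. We take for $L^s,L^u$ the parts of $L_v$ over $E_0^s,E_0^u$.

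Where $j>0$, the plane $L_v$ is the graph of a linear map $\Psi'_v:\J_v\to T_{\Phi v}\G_0$. By recurrence for $\mu$, its norm is again bounded along sequences of positive and of negative times. Let $\J_v=E^s\oplus E^c\oplus E^u$ be the Oseledets splitting according to the sign of the exponents. Comparing growth rates, $\Psi'_v$ maps $E^s\oplus E^c$ into $E_0^s$ and $E^u$ into $E_0^u$.

The form $q_0$ vanishes on $E_0^s$. By \eqref{tangent}, $q_{1,1}\ge0$ on $E^s\oplus E^c$. This space therefore meets $V$ trivially and has dimension at most $m$. Since the exponents of a symplectic cocycle are symmetric, its dimension is $m+\frac12\dim E^c$. Hence $E^c=0$, and we take for $L^s,L^u$ the parts of $L_v$ over $E^s,E^u$.

\underline{Step 4.} ($\omega=\omega_0$ on $L_v$) Both forms vanish on $L^s$ and on $L^u$, since Wronskians are constant in time. Let $(J^s,J_0^s)\in L^s$ and $(J^u,J_0^u)\in L^u$. Let $W_k$ be the Jacobi field with
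\[ W_k(-S_k)=-J^u(-S_k),\qquad W_k(T_k)=J^s(T_k). \]
By \eqref{hess}, both $W_k$ and $W_k'$ tend to $0$ at these two times. The decomposition of $J^s+J^u$ in the definition of $q_{S_k,T_k}$ is $Y=J^u+W_k$, $Z=J^s-W_k$. Hence
\[ q_{S_k,T_k}(J^s+J^u)=\omega(J^s,J^u)+\omega(J^s,W_k)-\omega(W_k,J^u). \]
The last two terms tend to $0$, as we see by evaluating them at $T_k$ and $-S_k$ respectively. So \eqref{tangent} gives $\omega_0(J_0^s,J_0^u)\le\omega(J^s,J^u)$. Changing the sign of $(J^s,J_0^s)$ gives equality.

\underline{Step 5.} (conclusion) By step 4 we have $j=j_0$ almost everywhere. Thus $\mu=\mu_0\neq0$, and together with step 3 this proves (i).

By the area formula, $\Phi$ pushes $j_0\mathfrak h$ forward to $\nu_0$ multiplied by the number of preimages. The number of geodesics of $\tilde\PP$ over a point of $\G_0$ is therefore locally integrable. It is also positive and $\Gamma$-invariant, hence almost everywhere constant. This proves (ii).

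In each flow box we have $j_0\|\Psi_v\|\le C$, because $L_v$ is the graph of $\Psi_v$. So $\|\Psi_v\|$ is $\mu$-integrable. For $J_0\in V_0$ and $x=(\Psi_vJ_0)(0)$, the inequalities \eqref{tangent} and \eqref{quarter} give $|J_0|_v^2\le C\langle Hx,x\rangle$. Hence $J_0\mapsto x$ is a bijection from $V_0$ onto $v^\perp$, and
\[ |x|^2\le\|\Psi_v\|^2\,|J_0|_v^2\le C\|\Psi_v\|^2\langle Hx,x\rangle . \]
This proves (iii), with $u(v)=C\|\Psi_v\|$.
\end{proof}

\subsection{All geodesics are minimal}

We need the following facts from Pesin theory for the Liouville measure \cite{BP,PS}. Through almost every vector $v$ with $m$ positive exponents there passes a local unstable manifold $W^u(v)$. It is an embedded $m$-disc whose points stay close to the backward orbit of $v$ and are asymptotic to it. By absolute continuity, a given Liouville null set meets $W^u(v)$ in a set of zero $m$-volume for almost every such $v$.

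\begin{theorem}\label{nocp}
We have $\PP=SM$. In particular $g$ has no conjugate points.
\end{theorem}

\begin{proof}
\underline{Step 1.} (an unstable disc in $\PP$) By Poincar\'e recurrence, the vectors outside $\PP$ whose backward orbit converges to $\PP$ form a null set. So for almost every $v\in\PP$, almost all of $W^u(v)$ lies in $\PP$. As $\PP$ is closed, $W^u(v)\subset\PP$.

By proposition \ref{liouville} we can fix such a $v$, lifted to $S\tilde M$, for which only finitely many geodesics of $\tilde\PP$ lie over $\Phi v$. Distinct points of $W^u(v)$ lie on distinct geodesics, all with backward endpoint $v^-$. So we can choose a closed $m$-disc $D\subset W^u(v)$, with $v$ in its interior, such that $v'^+\ne v^+$ for all $v'\in\partial D$.

\underline{Step 2.} (filling large balls) The map $F:D\times\R\to\tilde M$ given by $F(v',t)=c_{v'}(t)$ is continuous and proper. It is injective by corollary \ref{local} (i). By invariance of domain, the frontier of its image lies in $F(\partial D\times\R)$. The closure of the latter set in $\tilde M\cup\partial\Gamma$ does not contain $v^+$. So the distance from $c_v(t)$ to this set tends to infinity as $t\to+\infty$. Hence arbitrarily large balls are covered by geodesics of $\tilde\PP$ with backward endpoint $v^-$.

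Move the centres of these balls into a compact set by $\Gamma$ and pass to a limit. We obtain $\eta\in\partial\Gamma$ such that every point of $\tilde M$ lies on a geodesic of $\tilde\PP$ with backward endpoint $\eta$. The set of such $\eta$ is closed and $\Gamma$-invariant, so it is all of $\partial\Gamma$.

\underline{Step 3.} (filling the fibres) Fix $x\in\tilde M$. The continuous map $v\mapsto v^-$ from the compact set $\tilde\PP\cap S_x\tilde M$ to $\partial\Gamma$ is onto by step 2. It is injective by corollary \ref{local} (i). Thus $\tilde\PP\cap S_x\tilde M$ is a subset of an $m$-sphere which is homeomorphic to $S^m$. By invariance of domain it is the whole sphere.
\end{proof}

\section{The Anosov property}\label{s4}

All geodesics of $\tilde M$ are now known to be minimal, so $d$ is smooth off the diagonal. In this section we prove the following.

\begin{theorem}\label{anosov}
The geodesic flow of $g$ is Anosov.
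\end{theorem}

We compare the Jacobians of the exponential maps of $g$ and $g_0$. Put
\[ \Lambda(y,z):=\log\big(1+\Theta_0(f(y),f(z))\big),\qquad G(y,z):=\log\Theta(y,z)-\Lambda(y,z), \]
and $G_T(v):=G(c_v(0),c_v(T))$. By (A4) and the Morse lemma, $\Lambda$ is additive along $g$-geodesics up to a bounded error. It changes by a bounded amount when the endpoints do. Hence \eqref{factor} gives, for $S,T\geq1$,
\begin{equation}\label{subadd}
\begin{split}
G_{S+T}(v)&=G_S(v)+G_T(\phi^Sv)+\log\det H(c_v(0),c_v(S),c_v(S+T))+O(1)\\
&\le G_S(v)+G_T(\phi^Sv)+C .
\end{split}
\end{equation}
For segments of length $\ge1$, the bound \eqref{hess} has two further consequences. First, $\|A^{-1}\|\le C$. Second, $G$ changes by at most $C(1+s)$ when an endpoint slides a distance $s$ along the geodesic.

\subsection{Two estimates inherited from the background metric}

\begin{lemma}\label{inherit}
There are constants $R\geq1$ and $\kappa>0$ with the following properties.
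\begin{itemize}
\item[(i)] If $d(y,y')\le R$ and $x\neq y,y'$, then the unit vectors $v,v'$ at $x$ pointing to $y,y'$ satisfy $|v-v'|\le Ce^{-\kappa d(x,y)}$.
\item[(ii)] If $d(y_0,z_0)$ is large, then
\[ C^{-1}\le\int_{B(y_0,R)}\int_{B(z_0,R)}e^{-G(y,z)}\,dz\,dy\le C . \]
\end{itemize}
\end{lemma}

\begin{proof}
We begin with (ii), which fixes $R$. In polar coordinates around $y$ we find
\[ \int_{B(y_0,R)}\int_{B(z_0,R)}\frac{dz\,dy}{\Theta(y,z)}=\int|c\cap B(y_0,R)|\cdot|c\cap B(z_0,R)|\,d\nu(c). \]
Here $|\cdot|$ denotes length, and $c$ ranges over the geodesics meeting the two balls in this order. The integrand on the right is at most $4R^2$. It is at least $R^2$ if $c$ meets the two concentric balls of radius $R/2$.

The same formula for $g_0$, together with (A4), shows that the $g_0$-geodesics passing through balls of a fixed radius around $f(y_0)$ and $f(z_0)$ have $\nu_0$-measure comparable to $e^{-\Lambda(y_0,z_0)}$. For large $R$, the Morse lemma places the preimage under $\Phi$ of one such set among the geodesics meeting the two smaller balls. It also places all geodesics meeting the two larger balls in the preimage of another such set. Now (ii) follows from $\Phi_*\nu=n_0\nu_0$.

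For (i) we may assume that $x$ lies in a fixed compact set and that $d(x,y)$ is large. By the Morse lemma, the visual distance between $v^+$ and $v'^+$ is exponentially small in $d(x,y)$. The pairs $\Phi v,\Phi v'$ lie in a fixed compact subset of $\G_0$. So (A2) gives $|Q(\Phi v,\Phi v')|\le Ce^{-2\kappa d(x,y)}$ for some $\kappa>0$. On the other hand, shortening the two corners at $x$ in proposition \ref{exchange}, with $S=T=1$, gives $Q(\Phi v,\Phi v')\le-C^{-1}|v-v'|^2$.
\end{proof}

\subsection{Tame segments}

Lemma \ref{inherit} (ii) controls $G$ only on average. To obtain pointwise bounds we need segments that are quantitatively far from having conjugate points.

\begin{definition}
A geodesic segment $c:[0,T]\to\tilde M$ of integer length $T\ge2$ is \emph{$N$-tame} if $T\le N$ and $\|H(c(0),c(i),c(T))^{-1}\|\le N$ for all integers $0<i<T$.
\end{definition}

\begin{lemma}\label{tame}
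There is a constant $K$ such that every $N$-tame segment has the following properties.
\begin{itemize}
\item[(i)] Let $i$ be an integer with $s:=\min(i,T-i)\ge K\log N$. For $y\in B(c(0),R)$ and $z\in B(c(T),R)$, the segment from $y$ to $z$ has a tangent vector within distance $e^{-\kappa s/2}$ of $\dot c(i)$.
\item[(ii)] $|G(c(0),c(T))|\le K\log N$.
\item[(iii)] $\|A(c(0),c(T))^{-1}\|\le N^Ke^{-\kappa T/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
\underline{Step 1.} (broken geodesics) Parametrize the hypersurface $\Sigma_i=\exp(\dot c(i)^\perp)$ by $x_i\in\R^m$. For small $x=(x_0,\dots,x_T)$ put
\[ E(x)=\sum_{i=1}^Td(x_{i-1},x_i). \]
If $E$ is critical with respect to $x_i$, the broken geodesic has no corner at $x_i$. The Hessian $\HH(x)$ of $E$ in the variables $x_1,\dots,x_{T-1}$ is block tridiagonal. The mixed derivatives $E_{i-1,i}$ are uniformly invertible. Also $\HH(x)$ is $C$-Lipschitz in $x$ for the Euclidean and operator norms, with $C$ independent of $T$.

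The matrix $\HH(0)$ is positive definite. Minimizing over all interior variables except $x_i$ shows that the $i$-th diagonal block of $\HH(0)^{-1}$ is $H(c(0),c(i),c(T))^{-1}$. Taking the trace, we get $\|\HH(0)^{-1}\|\le mN^2$. Therefore
\[ \HH(x)\ge(2mN^2)^{-1}\qquad\text{for }|x|\le(CN^2)^{-1}. \]
Prescribe $x_0,x_T$ and possibly one more variable, all of size at most $(CN^4)^{-1}$. By convexity, $E$ has a unique critical point in the remaining variables in this region. It is a $CN^2$-Lipschitz function of the prescribed data. As all geodesics are minimal, there is a constant $K_1$ such that:
\begin{itemize}
\item[(a)] $d(c(0),x_i)+d(x_i,c(T))\ge T+|x_i|^2/(4mN^2)$ for $|x_i|\le N^{-K_1}$.
\item[(b)] For $|x_0|,|x_T|\le N^{-K_1}$, the mixed Hessian $D=\partial_{x_0}\partial_{x_T}d(x_0,x_T)$ is $N^{K_1}$-Lipschitz, and $\log\Theta(x_0,x_T)$ varies by at most $C$.
\end{itemize}
Here (a) follows from the lower bound on $\HH$. For (b) we use, at the critical point, the identities
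\[ D=-E_{0,1}\,(\HH^{-1})_{1,T-1}\,E_{T-1,T},\qquad |\det D|=\frac{\prod_{i=1}^T|\det E_{i-1,i}|}{\det\HH}. \]
The second is the discrete Hill formula. It holds because the minor of $\HH$ complementary to the corner block is block triangular. By these identities the derivatives of $D$ and of $\log|\det D|$ are $O(N^6)$. Finally, $|\det D|$ is comparable to $1/\Theta(x_0,x_T)$.

Statement (b) also holds for subsegments of length $\geq2$ with integer endpoints, since their Hessians are principal submatrices of $\HH$.

\underline{Step 2.} (proof of (i)) Let $F=d(y,\cdot)+d(\cdot,z)$. By lemma \ref{inherit} (i), replacing $y,z$ with $c(0),c(T)$ changes the gradient of each summand near $c(i)$ by at most $Ce^{-\kappa s}$. So (a) gives, for $|x_i|\le N^{-K_1}$,
\[ F(x_i)-F(0)\ge\frac{|x_i|^2}{4mN^2}-Ce^{-\kappa s}|x_i| . \]
If $K$ is large, it follows that $F|_{\Sigma_i}$ has a local minimum with $|x_i|\le CN^2e^{-\kappa s}$. At this point, the direction arriving from $y$ and the direction leaving towards $z$ are both $CN^2e^{-\kappa s}$-close to $\dot c(i)$. They have the same component tangent to $\Sigma_i$, so they coincide. For large $K$ we have $CN^2e^{-\kappa s}\le e^{-\kappa s/2}$, which proves (i).

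\underline{Step 3.} (proof of (ii) and (iii)) Let $i_0=\lceil K_2\log N\rceil$ with a large constant $K_2$. If $T\le4i_0$, then (ii) follows from $|G_T|\le CT$. Otherwise let $y,z$ be as in (i). By step 2, the segment from $y$ to $z$ crosses $\Sigma_{i_0}$ and $\Sigma_{T-i_0}$ within $N^{-K_1}$ of $c$. Sliding endpoints and applying (b) to the middle subsegment, we obtain
\[ G(y,z)=G(c(i_0),c(T-i_0))+O(i_0)=G(c(0),c(T))+O(i_0). \]
So (ii) follows from lemma \ref{inherit} (ii).

By lemma \ref{inherit} (i), the derivative $\partial_{x_0}d(0,x_T)$ varies by at most $Ce^{-\kappa T}$ as $x_T$ varies in the unit ball. Taylor's formula and (b) give, for $0<r\le N^{-K_1}$,
\[ \|D(0,0)\|\le Ce^{-\kappa T}/r+N^{K_1}r . \]
Choose $r=N^{-K_1}e^{-\kappa T/2}$. Since $\|D(0,0)\|=\|A(c(0),c(T))^{-1}\|$, this proves (iii).
\end{proof}

\subsection{Uniform growth of Jacobi fields}

We use the semi-uniform ergodic theorem \cite{Sch,SS}. It says that for a subadditive sequence of continuous functions $F_T$ over a compact dynamical system, $\lim\frac1T\max F_T$ is the supremum over all ergodic measures of the almost sure limit of $\frac1TF_T$. From now on $T$ is an integer and $A_T(v):=A(c_v(0),c_v(T))$.

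\begin{prop}\label{uniform}
As $T\to\infty$ we have, uniformly in $v\in SM$,
\[ G_T(v)=o(T),\qquad \log\|A_T(v)^{-1}\|\le-\kappa T/2+o(T). \]
\end{prop}

\begin{proof}
\underline{Step 1.} (typical segments are tame) Let $\lambda$ be any ergodic probability measure for $\phi^1$. By \eqref{subadd}, the sequence $F_T=G_T+C$ is subadditive, and $|F_T|\le CT$. By Kingman's theorem, $F_T/T$ converges almost everywhere to a constant $\chi$.

Given $\e>0$, choose $k$ with $\frac1k\int F_k\,d\lambda<\chi+\e$. Cut a segment of length $t$ into blocks of length $k$ and average over the $k$ possible offsets. This gives $F_t\le\frac1k\sum_{l<t}F_k\circ\phi^l+Ck$. By Birkhoff's theorem, for almost every $v$ and all large $T$,
\[ \max_{0<i<T}\big[F_i(v)+F_{T-i}(\phi^iv)\big]\le(\chi+2\e)T . \]
So the equality in \eqref{subadd} gives $\min_i\log\det H(c_v(0),c_v(i),c_v(T))\ge-o(T)$. Since $0<H\le C$, the segment $c_v|_{[0,T]}$ is $N$-tame with $N=e^{o(T)}$. By lemma \ref{tame}, both assertions of the proposition hold $\lambda$-almost everywhere.

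\underline{Step 2.} (upper bounds) We have $|\det A|\,\|A^{-1}\|=\|\wedge^{m-1}A\|$. So by \eqref{factor}, the sequence $G_T+\log\|A_T^{-1}\|$ is also subadditive up to a constant. Step 1 and the semi-uniform ergodic theorem give, uniformly on $SM$,
\begin{equation}\label{upper}
G_T\le o(T),\qquad G_T+\log\|A_T^{-1}\|\le-\kappa T/2+o(T).
\end{equation}
It remains to prove $G_T\ge-o(T)$ uniformly.

\underline{Step 3.} (lower bound) Fix $v$ and a large $T$. The map $A_T$ and the flow $\phi^T$ have derivatives of size at most $e^{CT}$, and $\|A_T^{-1}\|\le C$. So there is a constant $K_3$ such that, with $\delta=e^{-K_3T}$,
\[ G_T(v'')\le G_T(v)+C\qquad\text{for all $v''$ within distance $\delta$ of }v. \]
Put $N=\delta^{-4n}$ and $T'=K_4T$. Here the integer $K_4\geq2$ is a constant so large that $T'\ge K\log N$ and $e^{-\kappa T'/2}\le\delta/2$.

By proposition \ref{liouville} (iii) and Markov's inequality, the vectors $v'$ for which $c_{v'}|_{[-T',T']}$ is not $N$-tame have Liouville measure at most
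\[ CT'N^{-1/2}=CT'\delta^{2n}. \]
The ball of radius $\delta/2$ around $v$ has measure at least $C^{-1}\delta^{2n-1}$. For large $T$ it therefore contains a vector $v'$ for which this segment is $N$-tame.

Let $y\in B(c_{v'}(-T'),R)$ and $z\in B(c_{v'}(T'),R)$. By lemma \ref{tame} (i), the segment from $y$ to $z$ has a tangent vector $v''$ within $\delta$ of $v$. It reaches $y$ and $z$ at times $\mp T'+O(1)$. By \eqref{subadd} and \eqref{upper},
\[ G(y,z)\le G_{T'}(\phi^{-T'}v'')+G_T(v'')+G_{T'-T}(\phi^Tv'')+C\le G_T(v)+o(T). \]
This holds for all such $y,z$, with an error term independent of $v$. The upper bound in lemma \ref{inherit} (ii) now forces $G_T(v)\ge-o(T)$.
\end{proof}

\begin{proof}[Proof of \ref{anosov}]
By Eberlein's theorem \cite[Theorem 3.2]{Eb}, a closed manifold without conjugate points is Anosov if it has no nonzero Jacobi field which is bounded on $\R$. Let $J$ be a bounded Jacobi field along $c$, and put $H=H(c(-T),c(0),c(T))$. By \eqref{subadd} and proposition \ref{uniform} we have $\log\det H=o(T)$. Hence $\|H^{-1}\|\le e^{o(T)}$.

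Write $J=Y+Z$ with $Y(-T)=0$ and $Z(T)=0$. Then $J(T)=A(c(0),c(T))HY(0)$, so proposition \ref{uniform} gives
\[ |Y(0)|\le e^{-\kappa T/2+o(T)}\sup|J| . \]
Reversing $c$ gives the same bound for $Z(0)$. Letting $T\to\infty$, we obtain $J(0)=0$. The origin on $c$ was arbitrary, so $J=0$.
\end{proof}

\section{Conjugacy and rigidity}\label{s5}

\begin{proof}[Proof of \ref{main}]
Parts (i) and (ii) are theorems \ref{nocp} and \ref{anosov}. As both metrics are Anosov, $\Phi$ is a bijection between their spaces of geodesics. So $n_0=1$ and $\Phi_*\nu=\nu_0$.

The Morse correspondence between Anosov metrics is induced by a H\"older orbit equivalence $SM\to SM_0$, cf.\ \cite{Kn}. Corresponding closed orbits have equal periods. By the Liv\v sic theorem \cite[Theorem 19.2.9]{KH}, we can shift this map along the orbits to obtain a conjugacy. The conjugacy preserves $dt$ and induces $\Phi$, so it preserves the Liouville measures. Their total masses are $\vol(M,g)\vol(S^m)$ and $\vol(M_0,g_0)\vol(S^m)$.
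\end{proof}

\begin{proof}[Proof of \ref{rigid}]
By theorem \ref{main}, $g$ is Anosov and has the same marked length spectrum as $g_0$. For surfaces we conclude by theorem \ref{known}.

If $g=\rho^2g_0$ with $\rho>0$, we follow Katok \cite{Ka}. Since $\ell=\ell_0$, the mean of $\rho$ along every closed $g_0$-geodesic is at least $1$. Periodic measures are dense among the invariant measures of the $g_0$-flow \cite{Si}. So the mean of $\rho$ over $(M,g_0)$ is at least $1$. The volumes agree, so the mean of $\rho^n$ is $1$. Equality in H\"older's inequality gives $\rho\equiv1$.
\end{proof}

\begin{proof}[Proof of \ref{dyn}]
(i) The two manifolds have the same dimension $n\ge3$, so each has the same fundamental group as its unit tangent bundle. The conjugacy thus identifies the fundamental groups. It matches the closed geodesics in corresponding free homotopy classes and preserves their lengths. Hence $L=L_0$, and theorem \ref{main} applies.

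(ii) The Anosov property is open, so the other metrics in $\mathcal K$ form a compact set. By theorem \ref{main}, each of them satisfies $\ell(\gamma)\ne\ell_0(\gamma)$ for some $\gamma$. Since $\ell(\gamma)$ depends continuously on the metric, the claim follows by compactness.
\end{proof}

\begin{remark}
\begin{itemize}
\item[(i)] For $n\ge3$ we do not prove in general that $g$ is isometric to $g_0$. That would contain the conjecture of Burns and Katok. What theorem \ref{main} shows is that an Anosov metric is determined by its marked length spectrum among all Riemannian metrics if and only if it is determined among Anosov metrics.
\item[(ii)] The hyperbolicity of $g_0$ is used in an essential way, first of all through the nondegenerate form $q_0$. We do not know whether the absence of conjugate points alone is determined by the marked length spectrum.
\end{itemize}
\end{remark}

\end{document}
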